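# Leverage of Order 1/log n Is the Threshold for Inference in Generalized Linear Models with Arbitrary Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** Regressions for binary or zero-inflated outcomes often contain many coefficients, such as multiway or network fixed effects. Least squares gives asymptotically normal contrasts in the linear model whenever the largest leverage $h$ tends to zero. With a nonlinear link, existing guarantees need a special design or polynomial decay of $h$. We ask what is needed when the design is arbitrary. We multiply each observation's estimating function by an artificial weight whose mean is one and whose higher moments vanish, and solve the weighted equation by a projected iteration. Suppose that the outcomes and linear predictors are bounded and the link is analytic. If $h\le c/\log n$, every contrast is then estimated with negligible bias and is asymptotically normal with the usual sandwich variance. In logit and probit models this variance is the Cramér–Rao bound. No other condition is placed on the design, and no sparsity is assumed. For these two links, a lower bound shows that the order $1/\log n$ cannot be relaxed.

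**Keywords:** Incidental parameters; Leverage; Inverse probability weighting; Higher-order bias; Network fixed effects

**MSC 2020:** 62J12, 62F12

## 1 Introduction

Studies of trade flows, matched employer–employee records and paired comparisons routinely fit nonlinear models with one parameter per country, worker or player. Each parameter is estimated from few observations, and the errors bias the coefficients of interest (Neyman and Scott, 1948). The same happens with many continuous covariates (Sur and Candès, 2019).

For least squares, one number decides whether standard inference is available: all contrasts are asymptotically normal if the largest diagonal entry $h$ of the hat matrix tends to zero (Huber, 1973). We seek the corresponding condition for a generalized linear model with $n$ observations and an arbitrary fixed design of rank $p$.

Two obstacles arise. First, when $h$ decays only logarithmically, no bias correction of fixed order suffices. Second, a general design does not split into independent groups, and its hat matrix can magnify the maximum norm by a factor of order $\sqrt p$. Small biases in many fitted values may therefore add up to a large bias in one of them. Even a uniformly accurate preliminary estimate cannot be taken for granted.

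Earlier work on nonlinear estimating equations in growing dimension requires $h$ or $p/n$ to decay polynomially (Huber, 1973; Haberman, 1977; Portnoy, 1988; Mammen, 1989; He and Shao, 2000). With identically distributed observations, the jackknife reaches $p\ll n^{2/3}$ (Lin et al., 2024), and iterated bootstrap corrections reach $p\le n^{\alpha}$ for fixed $\alpha<1$ (Koltchinskii, 2022). The proportional regime of Sur and Candès (2019) rests on Gaussian covariates. For fixed effects, Hahn and Newey (2004) and Fernández-Val and Weidner (2016) remove the leading bias, and Jochmans and Weidner (2019) treat linear models on networks.

The closest results are the higher-order orthogonal moments of Bonhomme, Jochmans and Weidner (2024, 2026) and Bonhomme, Jochmans, Newey and Weidner (2026). At any fixed order, these need preliminary estimates that converge polynomially fast, and fully orthogonal moments exist only in special models. Dhaene and Weidner (2023) and Beyhum et al. (2026) iterate corrections to infinite order, in panels of independent units that each carry their own effect. We know of no result for general designs with subpolynomial leverage.

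Our weighting resembles that of Hong, Lu, Yang and Ghosh (2025). They multiply a residual by a visit indicator divided by its modelled intensity. This weight leaves the root of the population equation unchanged, and the remaining bias is a product of errors, so an ordinary sandwich variance applies. We introduce such a weight deliberately. An observation visited with probability $\pi$ receives a weight $W$ with $EW=1$ and $EW^k=\pi^{1-k}$. Bias arises from terms in which one observation appears $k\ge2$ times, and these terms carry the factor $W^k$. They would vanish at the fictitious value $\pi=\infty$, leaving only products of independent centered errors. No real weight has these moments, but a complex one does.

We do not claim complex randomization as our idea. It is used to cancel bias in measurement error models (Stefanski, 1989; Novick and Stefanski, 2002), and circle averages are used to extract derivatives (Lyness and Moler, 1967). Deleting repeated indices also underlies higher-order influence functions (Robins et al., 2008) and leave-out estimation (Kline et al., 2020).

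Our first contribution is to show that such a weighted equation can be solved for an arbitrary design, with no preliminary estimate and with uniform control of all fitted values. This gives efficient inference when $h\le c/\log n$. Our second contribution is to show that this order is the threshold.

Section 2 presents the model, the estimator and the main theorem. Section 3 gives the lower bound, Section 4 treats multiway arrays and networks, and Section 5 discusses limitations. All proofs are in the Appendix.

## 2 Proposed Method

### 2.1 Notation

Let $X$ be a nonzero, nonrandom matrix with $n\ge3$ rows, and let $Q$ have orthonormal columns spanning $\operatorname{col}(X)$. We write $|\cdot|$, $|\cdot|_\infty$ and $\|\cdot\|$ for the Euclidean, maximum and operator norms. The symbol $\circ$ is the entrywise product, $^\top$ is transposition without conjugation, $e_i$ is a coordinate vector, and $\iota=\sqrt{-1}$. Scalar functions act on vectors entrywise.

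| Symbol | Meaning |
|---|---|
| $H=QQ^\top$ | Hat matrix |
| $h_i=H_{ii}$, $h=\max_i h_i$ | Leverages and their maximum |
| $u=X\beta$, $\mu=F(u)$ | Linear predictors and means |
| $\theta=\ell^\top u$, $\ell\in\operatorname{col}(X)$ | Target contrast |
| $\omega_i=(W_i,V_i)$ | Artificial weight and smoothed outcome |

Every estimable linear function of $\beta$ is a contrast. If $X$ has full column rank, $\nu^\top\beta$ corresponds to $\ell=X(X^\top X)^{-1}\nu$. Then $|\ell|^2=\nu^\top(X^\top X)^{-1}\nu$ is the familiar variance scale.

### 2.2 Assumptions and models

Fix a link $F$, a positive function $a$, and constants $B,L>0$. The estimating function is
$$\psi(y,t)=a(t)\{y-F(t)\}.$$
A dot denotes differentiation in the last argument.

**Assumption 1 (Mean model).** The outcomes $Y_1,\dots,Y_n$ are independent, $|Y_i|\le L$, $EY_i=F(u_i)$, and $|u|_\infty\le B$.

**Assumption 2 (Analytic monotone score).** The functions $a$ and $F$ are real analytic on an open interval containing $[-B,B]$, and $\dot\psi\{F(t_0),t\}<0$ for all $t_0,t\in[-B,B]$.

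Assumption 1 leaves the outcome distributions otherwise unspecified. Assumption 2 holds with $a=1$ for any analytic link with $F'>0$. It holds for the logit and probit likelihood scores, $a=F'/\{F(1-F)\}$, because $\log F$ and $\log(1-F)$ have negative second derivatives. It also holds for $\psi(y,t)=ye^{-t}-1$, the multiplicative transformation that Hong et al. (2025) apply to zero-inflated outcomes.

Throughout, $c$ and $C$ denote positive constants that depend only on $(F,a,B,L)$.

### 2.3 Identification and estimation

Draw independent weights $W_i=3e^{\iota\Phi_i}$, independently of the data, where $\Phi_i$ has density $(1+\tfrac23\cos\phi)/(2\pi)$ on $[-\pi,\pi]$. Given the data, draw independent $V_i$ with densities
$$\frac1{12L}\Big(1+\frac{Y_iv}{12L^2}\Big),\qquad |v|\le6L .$$
This step is a form of randomized response (Warner, 1965). Each $\omega_i=(W_i,V_i)$ lies in $\Omega=\{(w,v)\in\mathbb C\times\mathbb R:|w|\le3,\ |v|\le6L\}$.

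**Lemma 1.** *Under Assumption 1:*

*(a) If $f$ is holomorphic on $|w|<3$ and continuous on $|w|\le3$, then $Ef(W_i)=f(0)+f'(0)$.*

*(b) $E(V_i\mid Y_i)=Y_i$.*

*(c) If $g:\Omega^n\to\mathbb R$ is 1-Lipschitz, then $Ee^{t\{g(\omega)-Eg(\omega)\}}\le e^{Ct^2}$ for all real $t$. This remains true when any of the $V_i$ are replaced by $\mu_i$.*

Part (a) keeps only the first-order effect of each observation. Parts (b) and (c) supply dimension-free concentration without changing any mean.

Define $s\{(w,v),\zeta\}=w\,\psi(v,\zeta)$. By compactness, there are $r_0,\lambda,\Lambda>0$ such that the following hold on the rectangle
$$\mathcal D=\{\zeta\in\mathbb C:|\operatorname{Re}\zeta|\le B+r_0,\ |\operatorname{Im}\zeta|\le r_0\}.$$

- The functions $a$ and $F$ are holomorphic near $\mathcal D$, and $aF'>0$ on $\mathcal D\cap\mathbb R$.
- $\operatorname{Re}\dot\psi\{F(t_0),\zeta\}\le-\lambda$ for all $|t_0|\le B$ and $\zeta\in\mathcal D$.
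- On $\Omega\times\mathcal D$, the functions $s,\dot s,\ddot s$ are bounded by $\Lambda$, and $s,\dot s$ are $\Lambda$-Lipschitz in $(w,v)$.

Set $\eta=\lambda/(2\Lambda^2)$, $\kappa=\lambda^2/(8\Lambda^2)$ and $K=\lceil10\kappa^{-1}\log n\rceil$. Let $\mathcal S$ be the complex span of the columns of $X$. Let $\Pi$ be the Euclidean projection onto the compact convex set $\mathcal K=\mathcal S\cap\mathcal D^n$. Starting from $z_0=0$, iterate
$$z_{k+1}=\Pi\,T_\omega z_k,\qquad T_\omega z=z+\eta H s(\omega,z),\tag{1}$$
where $s(\omega,z)$ has entries $s(\omega_i,z_i)$. The same $\omega$ is used at every step.

Repeat this for $M$ draws $\omega^1,\dots,\omega^M$, independent given the data, and put
$$\hat u=\frac1M\sum_{l=1}^M\operatorname{Re}z_K(\omega^l),\qquad\hat\theta=\ell^\top\hat u .$$
The computation consists of $O(M\log n)$ convex quadratic programs, and one vector $\hat u$ serves all contrasts.

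For the variance, let $d=(aF')(u)$ and define
$$\gamma=Q\{Q^\top\operatorname{diag}(d)Q\}^{-1}Q^\top\ell,\qquad\sigma^2=\sum_i\gamma_i^2a(u_i)^2\operatorname{Var}(Y_i).$$
Let $\hat\gamma$ be $\gamma$ evaluated at $\hat u$. The sandwich estimator is $\hat\sigma^2=\sum_i\hat\gamma_i^2\psi(Y_i,\hat u_i)^2$.

### 2.4 Asymptotic properties

**Condition 1.** $h\le c_0/\log n$.

**Condition 2.** The variances $\operatorname{Var}(Y_i)$ are bounded below by a fixed positive constant.

**Theorem 2.** *There is $c_0>0$, depending only on $(F,a,B,L)$, with the following property. Under Assumptions 1–2 and Condition 1, for every $M\ge1$ and every nonzero $\ell\in\operatorname{col}(X)$:*

*(i) $|E\hat\theta-\theta|\le Cn^{-8}|\ell|$ and $E(\hat\theta-\theta)^2\le C|\ell|^2$. For $t\ge1$,*
$$P(|\hat\theta-\theta|>t|\ell|)\le2e^{-ct^2}+Cn^{-8}.$$

*(ii) The estimator is asymptotically linear:*
$$E\Big\{\hat\theta-\theta-\sum_i\gamma_i\psi(Y_i,u_i)\Big\}^2\le C\,(h^{1/4}+M^{-1})\,|\ell|^2 .$$

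*(iii) Suppose also that Condition 2 holds. Along any sequence of designs, parameters and contrasts with $n\to\infty$ and $M\to\infty$,*
$$\hat\sigma/\sigma\xrightarrow{p}1,\qquad(\hat\theta-\theta)/\hat\sigma\xrightarrow{d}N(0,1).$$

Some comments on the conditions are in order. Condition 1 is the only restriction on the design. If the leverages are balanced, so that $h=O(p/n)$, it allows $p$ of order $n/\log n$. Normality holds at that order, and $h\log n$ need not tend to zero. Taking $\ell=He_i$ in (i) also gives $|\hat u-u|_\infty\le C\sqrt{h\log n}$ with probability at least $1-Cn^{-7}$.

For binary outcomes and the likelihood score, $a(u_i)^2\operatorname{Var}(Y_i)=d_i$. With full column rank and $\theta=\nu^\top\beta$, this gives $\sigma^2=\nu^\top\{X^\top\operatorname{diag}(d)X\}^{-1}\nu$, the Cramér–Rao bound.

## 3 Sharpness of the Leverage Condition

Consider $N$ groups of $T$ binary outcomes, with success probability $F(\alpha_j)$ in group $j$. Here $n=NT$ and $h=1/T$. The contrast $\theta=N^{-1}\sum_j\alpha_j$ has $|\ell|^2=1/n$.

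**Theorem 3.** *Let $F$ be the logistic or standard normal distribution function. There is $c_1>0$, depending only on $(F,B)$, such that if $T\le c_1\log n$, every estimator $\tilde\theta$, randomized or not, satisfies*
$$\sup_{|\alpha|_\infty\le B}E(\tilde\theta-\theta)^2\ge\tfrac14\,n^{1/2}|\ell|^2 .$$

Thus Theorem 2(i) fails for every estimator once $c_0$ is replaced by a sufficiently large constant. In particular, the least squares condition $h\to0$ is not enough for these links. The proof uses the standard moment-matching method (Lepski et al., 1999; Cai and Low, 2011).

## 4 Application to Multiway and Network Fixed Effects

Write $u=Z\vartheta+G\alpha$, where $Z$ contains covariates and $G$ encodes the fixed effects. Let $h_Z$ be the largest leverage of the residuals from projecting $Z$ on $G$.

**Corollary 4.** *Suppose that Assumptions 1–2 hold and $h_Z\le c_0/(2\log n)$. Then Theorem 2 applies in each of the following cases.*

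*(a) The data form a complete two-way array with row and column effects, or a complete three-way array with all pairwise effects. Every side has length at least $8c_0^{-1}\log n$.*

*(b) Each observation is an edge $(j,k)$ of a multigraph, with effect $\alpha_j-\alpha_k$. The effective resistance across every edge is at most $c_0/(2\log n)$.*

*The resistance condition holds if the normalized Laplacian has spectral gap $\rho>0$ and every degree is at least $8(c_0\rho)^{-1}\log n$.*

Case (b) covers additive worker–firm models, after a change of sign on one side, and the Bradley–Terry and Thurstone models. Without covariates and on a connected graph, the scale $|\ell|^2$ of $\alpha_j-\alpha_k$ is the effective resistance between $j$ and $k$.

A spectral gap is not required. For example, join all vertices of a long cycle that are within distance $D$. The endpoints of each edge then have at least $D-1$ common neighbors, so the edge has resistance at most $2/(D+1)$. Hence $D$ of order $\log n$ suffices, although the graph mixes slowly.

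## 5 Discussion

For analytic links and bounded data, $1/\log n$ is the order of leverage below which every design admits standard inference for every contrast. The key step is to show that the iterates concentrate around their own means before anything is known about those means. This makes the iteration contract and removes the need for a preliminary estimate.

The results have limitations. The threshold is a worst-case statement, and particular contrasts can need less, as the conditional logit estimator shows. The constants in Theorems 2 and 3 do not match. Bounded predictors exclude models with vanishing success probabilities, and we do not treat unbounded or dependent outcomes. Finally, our tuning constants are conservative and we report no numerical experiments, so finite-sample performance remains to be studied.

## Appendix A: Proofs

### A.1 Proof of Lemma 1

The density of $\Phi_i$ equals $(1+e^{\iota\phi}/3+e^{-\iota\phi}/3)/(2\pi)$. By Cauchy's formula, its three terms contribute $f(0)$, $0$ and $f'(0)$ to $Ef(W_i)$. This proves (a), and (b) follows by integration.

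For (c), the marginal density of $V_i$ is at least $1/(24L)$ on its support, and that of $\Phi_i$ is at least $1/(6\pi)$. Their quantile functions are therefore Lipschitz. Hence $\omega$ has the law of a $C$-Lipschitz image of a standard Gaussian vector, also when some $V_i$ are replaced by constants. An $A$-Lipschitz function $f$ of such a vector satisfies $Ee^{t(f-Ef)}\le e^{t^2A^2/2}$ (Boucheron et al., 2013, Theorem 5.5). ∎

### A.2 Proof of Theorem 2

Since $h\ge1/n$, decreasing $c_0$ makes both $h$ and $1/n$ as small as we wish. The constants $c,C$ do not depend on $c_0$. We take $|\ell|=1$ and set
$$r=\min\{r_0/4,\ \lambda/(8\Lambda)\}.$$

Call a law on $\Omega^n$ *admissible* if it is the law of $\omega$ after some of the $V_i$, possibly none, are replaced by $\mu_i$. Under such a law the $\omega_i$ are independent and $Es(\omega_i,\zeta)=\psi(\mu_i,\zeta)$. We use three facts.

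- **(F1)** For $z\in\mathcal S$, $|z|_\infty\le\sqrt h\,|z|$. The set $\mathcal K$ has diameter at most $C\sqrt n$, and $\Pi$ is 1-Lipschitz.
- **(F2)** If $y\in\mathcal S$ and $|\Pi y-u|_\infty<r_0$, then $\Pi y=y$. Indeed, $\Pi y$ is then interior to $\mathcal K$ relative to $\mathcal S$.
- **(F3)** A real Lipschitz function on a subset of $\Omega^n$ extends to $\Omega^n$ with the same constant (McShane, 1934). By truncation, the extension can keep any upper and lower bounds.

Let $z_k^*$ denote iteration (1) started at the true value $z_0^*=u$. The next four lemmas are proved in Sections A.3–A.6.

**Lemma 5.** *Fix an admissible law and nonrandom $m,m'\in\mathcal D^n$. There is a set $\mathcal E(m,m')\subset\Omega^n$ of probability at least $1-2ne^{-c/h}$ on which*
$$|T_\omega z-T_\omega z'|\le(1-\kappa)|z-z'|$$
*for all $z,z'\in\mathcal K$ with $|z-m|_\infty\le2r$ and $|z'-m'|_\infty\le2r$.*

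**Lemma 6.** *Fix an admissible law and a nonrandom start in $\mathcal K$, and put $m_k=Ez_k$. There is a set $\mathcal G\subset\Omega^n$ of probability at least $1-n^{-10}$ such that, for $\omega\in\mathcal G$ and $k\le K$:*

*(a) $|z_k(\omega)-m_k|_\infty\le r$;*

*(b) $|z_k(\omega)-z_k(\omega')|\le C|\omega-\omega'|$ for all $\omega'\in\mathcal G$;*

*(c) $|z_k(\tilde\omega)-m_k|_\infty\le2r$ for every $\tilde\omega\in\Omega^n$ that differs from $\omega$ in a single coordinate $\omega_i$.*

**Lemma 7.** *(a) $\max_{k\le K}|Ez_k^*-u|\le Cn^{-8}$.*

*(b) The real part of $\ell^\top(z_K^*-u)$ equals $g(\omega)+\varepsilon$, where $g$ is $C$-Lipschitz, $Eg(\omega)=0$, and $E|\varepsilon|^q\le Cn^{-8}$ for $q=1,2,4$. The same holds for the imaginary part. Consequently,*
$$E|\ell^\top(z_K^*-u)|^4\le C,\qquad E|z^*_{K,i}-u_i|^2\le Ch .$$

**Lemma 8.** $E|\ell^\top(z_K^*-u)-\gamma^\top s(\omega,u)|^2\le Ch^{1/4}$.

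We first couple the feasible iteration with $z_k^*$. Let $(m_k,\mathcal G)$ and $(m_k^*,\mathcal G^*)$ come from Lemma 6 for the starts $0$ and $u$. The event
$$\mathcal G\cap\mathcal G^*\cap\bigcap_{k<K}\mathcal E(m_k,m_k^*)$$
has probability at least $1-3n^{-10}$. On it, Lemma 5 applies at every step, so
$$|z_K-z_K^*|\le(1-\kappa)^K|u|\le Bn^{1/2-10}.$$
Off this event we use the diameter bound in (F1). Therefore
$$E|z_K-z_K^*|^q\le Cn^{-8},\qquad q=1,2.\tag{2}$$

**Part (i).** By (2) and Lemma 7(b),
$$\hat\theta-\theta=\frac1M\sum_lg(\omega^l)+\bar\varepsilon,\qquad E|\bar\varepsilon|+E\bar\varepsilon^2\le Cn^{-8}.$$
The first term has mean zero. By Jensen's inequality and Lemma 1(c), its moment generating function is at most $e^{Ct^2}$. All three claims follow, using Markov's inequality for $\bar\varepsilon$.

**Part (ii).** The definition of $\gamma$ gives $H(d\circ\gamma)=\ell$. Since $c\le d_i\le C$, we have $c\le|\gamma|\le C$, and (F1) gives $|\gamma|_\infty\le C\sqrt h$.

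By (2), Lemma 8 and Jensen's inequality, $\hat\theta-\theta$ differs from $M^{-1}\sum_l\operatorname{Re}\gamma^\top s(\omega^l,u)$ by at most $Ch^{1/4}$ in mean square. Given the data, this average has mean $\sum_i\gamma_i\psi(Y_i,u_i)$ and variance at most $C/M$.

**Part (iii).** Condition 2 bounds $\sigma$ away from zero. The summands $\gamma_i\psi(Y_i,u_i)$ are independent, centered and bounded by $C\sqrt h\to0$. Lindeberg's theorem and (ii) give $(\hat\theta-\theta)/\sigma\to N(0,1)$ in distribution.

It remains to treat $\hat\sigma$. Put $\hat d=(aF')(\hat u)$, whose entries lie in $[c,C]$. Then
$$\hat\gamma-\gamma=Q\{Q^\top\operatorname{diag}(\hat d)Q\}^{-1}Q^\top\{(d-\hat d)\circ\gamma\}.$$
With $\sigma_0=|\gamma\circ\psi(Y,u)|$, it follows that $|\hat\sigma-\sigma_0|\le C|\gamma\circ(\hat u-u)|$. Applying (i) to the contrast $He_i$ gives $E(\hat u_i-u_i)^2\le Ch$. Hence $E(\hat\sigma-\sigma_0)^2\le Ch$. Finally,
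$$E\sigma_0^2=\sigma^2,\qquad\operatorname{Var}(\sigma_0^2)\le C\sum_i\gamma_i^4\le Ch .$$
Thus $\hat\sigma/\sigma\to1$ in probability. ∎

### A.3 Proof of Lemma 5

Let $q_i^\top$ be the rows of $Q$, so that $|q_i|^2=h_i$ and $\sum_iq_iq_i^\top=I$. Define
$$\tau_i=\int_0^1\dot s\{\omega_i,\ m_i'+t(m_i-m_i')\}\,dt .$$
These variables are independent, with $|\tau_i|\le\Lambda$ and $\operatorname{Re}E\tau_i\le-\lambda$. Put
$$\mathcal E(m,m')=\Big\{\Big\|\sum_i(\tau_i-E\tau_i)q_iq_i^\top\Big\|\le\lambda/4\Big\}.$$

We use the matrix Bernstein inequality (Tropp, 2012, Theorem 1.6). Let $Z_i$ be independent centered complex $p\times p$ matrices with $\|Z_i\|\le R$. If $\|\sum EZ_iZ_i^*\|$ and $\|\sum EZ_i^*Z_i\|$ are at most $S$, then
$$P\Big(\Big\|\sum_iZ_i\Big\|\ge t\Big)\le2p\exp\Big(-\frac{t^2/2}{S+Rt/3}\Big).$$
Here $R=2\Lambda h$ and $S=\Lambda^2h$, which gives the stated probability.

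Define $\bar\tau_i$ in the same way as $\tau_i$, with $(z_i,z_i')$ in place of $(m_i,m_i')$. Since $\mathcal D$ is convex, $|\bar\tau_i-\tau_i|\le2r\Lambda\le\lambda/4$. With $A=\sum_i\bar\tau_iq_iq_i^\top$,
$$T_\omega z-T_\omega z'=Q(I+\eta A)Q^\top(z-z').$$
We have $\|A\|\le\Lambda$. On $\mathcal E(m,m')$ we also have $\operatorname{Re}(b^*Ab)\le-\lambda|b|^2/2$ for all $b\in\mathbb C^p$. Therefore
$$\|I+\eta A\|^2\le1-\eta\lambda+\eta^2\Lambda^2=1-2\kappa\le(1-\kappa)^2 .\qquad∎$$

### A.4 Proof of Lemma 6

Each $m_k$ lies in $\mathcal K$ by convexity. Define $\mathcal G_0=\Omega^n$ and
$$\mathcal G_{k+1}=\mathcal G_k\cap\{|z_k-m_k|_\infty\le r\}\cap\mathcal E(m_k,m_k),$$
and set $\mathcal G=\mathcal G_{K+1}$. Part (a) is then immediate.

For $\omega,\omega'\in\mathcal G_k$ and $j<k$, Lemma 5 and the Lipschitz property of $s$ give
$$|z_{j+1}(\omega)-z_{j+1}(\omega')|\le(1-\kappa)|z_j(\omega)-z_j(\omega')|+\eta\Lambda|\omega-\omega'| .$$
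So $z_k$ is $(\eta\Lambda/\kappa)$-Lipschitz on $\mathcal G_k$. This proves (b). Note that the bound constrains only the iterates before step $k$.

We now show by induction that $P(\mathcal G_k^c)\le6kne^{-c/h}$ for $k\le K+1$. For small $c_0$, the right side is at most $n^{-10}$.

Assume the bound for some $k\le K$. By (F1), $\operatorname{Re}z_{k,i}$ is $C\sqrt h$-Lipschitz on $\mathcal G_k$. Use (F3) to extend it to a function $g$ bounded by $B+r_0$. Then
$$|Eg-\operatorname{Re}m_{k,i}|\le2(B+r_0)P(\mathcal G_k^c)\le r/4 .$$
Lemma 1(c) yields
$$P\{\mathcal G_k,\ |\operatorname{Re}(z_{k,i}-m_{k,i})|>r/2\}\le P(|g-Eg|>r/4)\le2e^{-c/h}.$$
The imaginary part is treated identically. A union bound over $i$, together with Lemma 5, gives $P(\mathcal G_k\setminus\mathcal G_{k+1})\le6ne^{-c/h}$. This closes the induction.

For (c), suppose that $\tilde\omega$ differs from $\omega\in\mathcal G$ only at coordinate $i$. Write $\Delta_k=|z_k(\tilde\omega)-z_k(\omega)|$. We claim that $\Delta_k\le2\eta\Lambda\sqrt h/\kappa$.

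The claim holds at $k=0$. If it holds at $k$, then (F1) gives
$$|z_k(\tilde\omega)-z_k(\omega)|_\infty\le2\eta\Lambda h/\kappa\le r,$$
so both iterates lie within $2r$ of $m_k$. For every $z\in\mathcal K$,
$$|T_{\tilde\omega}z-T_\omega z|\le2\eta\Lambda|He_i|\le2\eta\Lambda\sqrt h .$$
Applying Lemma 5 at $\omega$ gives $\Delta_{k+1}\le(1-\kappa)\Delta_k+2\eta\Lambda\sqrt h$. This proves the claim, and with it (c). ∎

### A.5 Proof of Lemma 7

We use Lindeberg's replacement method. Let $\omega^{(j)}$ be $\omega$ with $V_i$ replaced by $\mu_i$ for all $i>j$, and put $m_k^{(j)}=Ez_k^*(\omega^{(j)})$. Since $s(\omega^{(0)},u)=0$, we have $m_k^{(0)}=u$ for all $k$.

Let $D\sqrt n$ bound the diameter of $\mathcal K$. We prove by induction on $j$ that
$$\max_{k\le K}|m_k^{(j)}-u|\le jD\,n^{1/2-10}.\tag{3}$$
The case $j=n$ gives (a).

Assume (3) for $j-1$, so that $|m_k^{(j-1)}-u|_\infty\le r$ for all $k\le K$. Let $\mathcal G$ be the set from Lemma 6 for the law of $\omega^{(j-1)}$ and the start $u$. The vectors $\omega^{(j-1)}$ and $\omega^{(j)}$ share all coordinates except the $j$th. Condition on the shared coordinates, and let $\mathcal A$ be the event that $\omega^{(j-1)}\in\mathcal G$ has positive conditional probability. Then $P(\mathcal A^c)\le n^{-10}$.

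Work on $\mathcal A$, and let $f_k(w,v)$ be the value of $z_k^*$ when the $j$th coordinate is $(w,v)$. By Lemma 6(c),
$$|f_k(w,v)-u|_\infty\le3r<r_0\qquad\text{for all }(w,v)\in\Omega,\ k\le K .$$
By (F2), no projection is active. Hence $f_k(\cdot,v)$ is a composition of holomorphic maps on $|w|<3$, and it is continuous on $|w|\le3$. Lemma 1(a) gives
$$Ef_k(W_j,v)=f_k(0,v)+\partial_wf_k(0,v).$$

At $w=0$, observation $j$ is absent from the iteration, so $y_k:=f_k(0,v)$ does not depend on $v$. The derivative $b_k:=\partial_wf_k(0,v)$ satisfies $b_0=0$ and
$$b_{k+1}=b_k+\eta H\Big\{\sum_{i\ne j}e_i\,\dot s(\omega_i^{(j)},y_{k,i})\,b_{k,i}+e_j\,\psi(v,y_{k,j})\Big\}.$$
Thus $b_k$ is affine in $v$. The variable $V_j$ has mean $\mu_j$ and is independent of $W_j$ and of the shared coordinates. It follows that, on $\mathcal A$,
$$Ef_k(W_j,V_j)=Ef_k(W_j,\mu_j).$$
Consequently $|m_k^{(j)}-m_k^{(j-1)}|\le D\sqrt n\,P(\mathcal A^c)$, which proves (3).

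For (b), the function $\operatorname{Re}\ell^\top(z_K^*-u)$ is bounded by $D\sqrt n$ and is $C$-Lipschitz on $\mathcal G^*$. Let $g_0$ be an extension from $\mathcal G^*$ with the same two properties. The functions differ with probability at most $n^{-10}$, so (a) gives $|Eg_0|\le Cn^{-8}$. Taking $g=g_0-Eg_0$ proves the decomposition. The imaginary part is identical.

The fourth-moment bound now follows from Lemma 1(c). For the last bound, use $z_{K,i}^*-u_i=(He_i)^\top(z_K^*-u)$ and $|He_i|^2=h_i$. ∎

### A.6 Proof of Lemma 8

Write $z=z_K^*$ and $R=\ell^\top(z-u)-\gamma^\top s(\omega,u)$. The entries of $s(\omega,u)$ are independent, bounded and centered. Lemma 7 therefore gives
$$|ER|\le Cn^{-8},\qquad E|R|^4\le C.\tag{4}$$

Since $z-u\in\mathcal S$, we have $\ell^\top(z-u)=\sum_i\gamma_id_i(z_i-u_i)$. Hence $R=R_1-\gamma^\top s(\omega,z)$, where
$$R_1=\sum_i\gamma_i\varphi_i(\omega_i,z_i),\qquad\varphi_i(\omega_i,\zeta)=s(\omega_i,\zeta)-s(\omega_i,u_i)+d_i(\zeta-u_i).$$

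On $\mathcal G^*\cap\mathcal E(u,u)$, all iterates $z_k^*$ with $k\le K$ lie within $2r$ of $u$, and no projection is active. Applying Lemma 5 to consecutive iterates gives
$$\eta|Hs(\omega,z)|=|T_\omega z_K^*-T_\omega z_{K-1}^*|\le(1-\kappa)^K|z_1^*-z_0^*|\le Cn^{-9}.$$
Since $\gamma=H\gamma$, we obtain $|R-R_1|\le Cn^{-9}$ on this event.

Put $\xi=\dot s(\omega,u)+d$, which has independent, bounded, centered entries. Define
$$J=|\gamma\circ(z-u)|+|Q^\top(\gamma\circ\xi)| .$$
By Lemma 7(b) and independence,
$$EJ^2\le2\sum_i\gamma_i^2\{E|z_i-u_i|^2+h_iE|\xi_i|^2\}\le Ch .$$
So the set $\mathcal H=\mathcal G^*\cap\mathcal E(u,u)\cap\{J\le h^{1/4}\}$ satisfies $P(\mathcal H^c)\le Ch^{1/2}$.

Take $\omega,\omega'\in\mathcal H$, with final iterates $z,z'$. The bound on $\ddot s$ and the Lipschitz property of $\dot s$ give
$$|\varphi_i(\omega_i,z_i)-\varphi_i(\omega_i,z_i')-\xi_i(z_i-z_i')|\le\Lambda(|z_i-u_i|+|z_i'-u_i|)\,|z_i-z_i'|,$$
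$$|\varphi_i(\omega_i,z_i')-\varphi_i(\omega_i',z_i')|\le\Lambda|z_i'-u_i|\,|\omega_i-\omega_i'| .$$
Multiply by $\gamma_i$, sum over $i$, and use $z-z'=QQ^\top(z-z')$ for the term involving $\xi$. The Cauchy–Schwarz inequality and Lemma 6(b) yield
$$|R_1(\omega)-R_1(\omega')|\le C\{J(\omega)+J(\omega')\}\,|\omega-\omega'|\le Ch^{1/4}|\omega-\omega'| .$$

Now let $\omega'$ be an independent copy of $\omega$. Extend the real and imaginary parts of $R_1$ from $\mathcal H$ by (F3). By Lemma 1(c), the event $\{\omega,\omega'\in\mathcal H\}$ contributes at most $Ch^{1/2}$ to $E|R(\omega)-R(\omega')|^2$. By (4) and the Cauchy–Schwarz inequality, its complement contributes at most $CP(\mathcal H^c)^{1/2}\le Ch^{1/4}$. Therefore
$$E|R|^2=|ER|^2+\tfrac12E|R(\omega)-R(\omega')|^2\le Ch^{1/4}.\qquad∎$$

### A.7 Proof of Theorem 3

Let $f=F^{-1}$ and $I=F([B/2,B])$. We first show that $f^{(k)}\ge(k-1)!\,c^k$ on $I$ for every odd $k$. For the logistic link,
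$$f^{(k)}(x)=(k-1)!\{x^{-k}+(1-x)^{-k}\}.$$
For the normal link, $f''=f(f')^2$. Hence $f^{(k)}=P_k(f)(f')^k$, where $P_1=1$ and $P_{k+1}(t)=P_k'(t)+ktP_k(t)$. The polynomial $P_k$ has nonnegative coefficients and leading term $(k-1)!\,t^{k-1}$. Since $f\ge B/2$ and $f'\ge1$ on $I$, the bound follows.

Let $k$ be the odd member of $\{T+1,T+2\}$. Let $x_0,\dots,x_k$ be equally spaced points that include both endpoints of $I$. Let $\pi_0$ put mass $2^{1-k}\binom kj$ on each $x_j$ with $j$ even, and let $\pi_1$ do the same for $j$ odd. For any smooth $g$, the finite-difference formula gives
$$\int g\,d(\pi_1-\pi_0)=2^{1-k}(|I|/k)^kg^{(k)}(x)\qquad\text{for some }x\in I .$$
Thus $\pi_0$ and $\pi_1$ have the same moments through order $T$. Using $k!\ge(k/e)^k$, we also obtain
$$\Delta:=\int f\,d(\pi_1-\pi_0)\ge e^{-C_1T},$$
where $C_1>0$ depends only on $(F,B)$.

Draw the success probabilities of the groups independently from $\pi_0$, or independently from $\pi_1$. The probability of any outcome pattern in a group is a polynomial of degree at most $T$ in its success probability. So the data have the same law under both priors, while the prior means of $\theta$ differ by $\Delta$.

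Under one of the priors, an integrable estimator therefore has mean error at least $\Delta/2$ in absolute value. The worst-case mean squared error of any estimator is thus at least $\Delta^2/4$. With $c_1=1/(4C_1)$, this is at least $n^{-1/2}/4=n^{1/2}|\ell|^2/4$. ∎

### A.8 Proof of Corollary 4

The hat matrix is the sum of the projection onto $\operatorname{col}(G)$ and the projection onto the residualized covariates. It therefore suffices to bound the leverages of $G$ by $c_0/(2\log n)$.

In case (a), each family of effects corresponds to averaging along one direction of the array. These projections commute, so the projection onto $\operatorname{col}(G)$ is dominated by their sum. Every leverage is then at most three divided by the shortest side.

In case (b), the leverage of edge $(j,k)$ is $(e_j-e_k)^\top(G^\top G)^+(e_j-e_k)$, which is its effective resistance. Let $\mathsf D$ be the degree matrix and $\mathcal L$ the normalized Laplacian. On a connected graph, this resistance equals $y^\top\mathcal L^+y$ with $y=\mathsf D^{-1/2}(e_j-e_k)$. It is at most $(\mathsf D_{jj}^{-1}+\mathsf D_{kk}^{-1})/\rho$, which proves the last claim. ∎
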